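\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\KK}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rmax}{r_{\max}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
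\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\wt}{wt}

\title{The maximal rank of invariant cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be an irreducible representation of a simple algebraic group of rank $\ell$ and let $X\subseteq V$ be any invariant irreducible cone of dimension at most $(\dim V)^{1/2-\eps}$ and at most $2^{\ell^{\eps/100}}$. We prove that, as $\ell\to\infty$, {\em every} vector of $V$ is a sum of $(1+o(1))\dim V/\dim X$ points of $X$, uniformly in $V$ and $X$. The exponent $1/2$ cannot be increased. This determines the maximal rank asymptotically for all cones of highest weight vectors with $\dim V\geq\ell^{2+\eps}$, and for arbitrary orbits when $\dim V\geq\ell^{4+\eps}$. The same method shows that the maximal rank can be smaller than the maximal monic rank, which answers a question of Bik, Draisma, Oneto and Ventura in the negative.
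\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We work over an algebraically closed field $\KK$ of characteristic zero. Representations are rational and of finite dimension, and varieties are identified with their $\KK$-points.

\subsection*{Invariant cones and their maximal rank}
Let $G$ be a connected reductive group and let $V$ be an irreducible representation of $G$. By an {\em invariant cone} we mean a non-zero irreducible closed subset $X\subseteq V$ that is stable under $G$ and under scalars. The centre of $G$ acts by scalars, so we may and do assume that $G$ is semisimple and acts with finite kernel. Throughout the paper we write
$$
N=\dim V,\qquad m=\dim X,\qquad \ell=\text{the rank of }G.
$$

\begin{definition}
The {\em $X$-rank} of $v\in V$ is the least number of points of $X$ with sum $v$. The {\em maximal rank} $\rmax(X)$ is the largest $X$-rank of a vector of $V$, and the {\em generic rank} is the $X$-rank of a general vector.
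\end{definition}

Tensor rank, Waring rank, skew-symmetric rank and Chow rank all arise from invariant cones. Counting parameters shows that the generic rank is at least $N/m$. Blomenhofer and Casarotti \cite[Theorem 1.1]{BC} proved that it is at most $N/m+m$ for every invariant cone. So the generic rank is known asymptotically whenever $m$ is small compared to $\sqrt N$.

The maximal rank is less well understood. It is at most twice the generic rank by Blekherman and Teitler \cite{BT}; see \cite{BHMT} for a refinement for homogeneous varieties. The factor $2$ was recently removed for two particular families. Buczy\'nski and Micha{\l}ek \cite{BM} showed that the maximal rank of three-way tensors with sides in fixed proportion is asymptotic to $N/m$. Brosch and Shapiro \cite{BS} showed that every form of degree $de$ in $n$ variables is a sum of $d^{n-1}$ $d$-th powers. This is the generic number for large $e$, and for $n=2$ it is the conjecture of Shapiro studied in \cite{BDOV}. Both papers look for points of $X$ whose sum is zero and whose tangent spaces span $V$, and both find such points by a construction made for the cone at hand. In this paper we find them using only the representation.

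\begin{example}\label{ex:line}
Let $V=\KK[x_1,\dots,x_n]_{(d)}$. The exponent of $x_2$ in a monomial of degree $d$ is never $-1$ modulo $d+2$. So {\em every} $p\in V$ satisfies
$$
\sum_{\zeta^{d+2}=1}\zeta\cdot p(x_1,\zeta x_2,x_3,\dots,x_n)=0.
$$
If $p$ lies on an invariant cone $X$, then so do all $d+2$ summands. For the cone of $d$-th powers and $p=(x_1+x_2)^d$, the tangent spaces at the summands span a space of dimension $(n-1)d+1$. When $n$ and $d$ are large, this is almost the largest conceivable value $n(d+2)$. So forcing the sum to be zero has cost very little. \hfill $\clubsuit$
\end{example}

\subsection*{Main results}

Our main theorem is a counterpart for the maximal rank of the theorem of Blomenhofer and Casarotti. It assumes nothing about $X$ except bounds on its dimension.

\begin{theorem}\label{thm:Main}
Let $0<\eps<1/2$ and put $\delta=\eps/100$. There is an $\ell_0$, depending only on $\eps$, with the following property. Suppose that $\ell\geq\ell_0$ and that $G$ is simple or, more generally, that the ranks of any two simple factors of $G$ have ratio at most $\ell^\delta$. Let $X\subseteq V$ be an invariant cone with
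$$
m\leq N^{1/2-\eps}\qquad\text{and}\qquad \log_2 m\leq \ell^{\delta}.
$$
Then
$$
\frac Nm\leq\rmax(X)\leq\left(1+\ell^{-\delta}\right)\frac Nm.
$$
The upper bound remains true if the summands must lie in a given non-empty open subset of $X$ that is stable under $G$ and under non-zero scalars.
\end{theorem}

The conclusion can fail when $m$ is of order $\sqrt N$, and it can fail for groups of bounded rank even when $m$ is large; see Remarks~\ref{rmk:half} and~\ref{rmk:rank}. We have not tried to optimize $\delta$, and we do not know whether the condition on $\log_2m$ is necessary. For cones over orbits this condition is automatic, and we obtain the following two results.

\begin{theorem}\label{thm:Orbits}
For every $\eps>0$ there are $\delta>0$ and $\ell_0$ such that the following statements hold for all simple groups $G$ of rank $\ell\geq\ell_0$ and all irreducible representations $V$ of $G$.
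\begin{enumerate}
\item[(i)] If $N\geq\ell^{2+\eps}$ and $X$ is the cone of highest weight vectors, then $\rmax(X)\leq(1+\ell^{-\delta})N/m$.
\item[(ii)] If $N\geq\ell^{4+\eps}$ and $v\in V$ is any non-zero vector, then every vector of $V$ is a linear combination of at most
$$
\left(1+\ell^{-\delta}\right)\frac{N}{\dim(\KK^*Gv)}
$$
elements of the orbit $Gv$.
\end{enumerate}
\end{theorem}

Part (i) concerns all flag varieties of $G$ in all their homogeneous embeddings, apart from those of dimension below $\ell^{2+\eps}$. Part (ii) solves Waring's problem asymptotically with an arbitrary vector in the role of a pure power. We spell out some instances.

\begin{corollary}\label{cor:Instances}
The maximal rank is asymptotic to the following quantities.
\begin{enumerate}
\item[(i)] $\binom nk/(k(n-k)+1)$ for the skew-symmetric rank on $\bigwedge^k\KK^n$, as $n\to\infty$, uniformly in $3\leq k\leq n-3$.
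\item[(ii)] $\binom{n+d-1}{d}/n$ for the Waring rank on $\KK[x_1,\dots,x_n]_{(d)}$, as $n\to\infty$, uniformly in $d\geq3$.
\item[(iii)] $\binom{n+d-1}{d}/\dim(\GL_n\cdot p)$ for sums of forms equivalent under $\GL_n$ to a given non-zero form $p$ of degree $d\geq5$, as $n\to\infty$, uniformly in $d$ and $p$.
\item[(iv)] $\binom{n+d-1}{d}/(d(n-1)+1)$ for sums of products of $d$ linear forms, as $n\to\infty$ with $d\geq3$ fixed.
\item[(v)] $n^d/(d(n-1)+1)$ for the tensor rank on $(\KK^n)^{\otimes d}$ with $n\geq2$ and $d\geq3$, as $n+d\to\infty$.
\end{enumerate}
\end{corollary}

The case $d=3$ of (v) is due to Buczy\'nski and Micha{\l}ek \cite{BM}, who have a better error term.\bigskip

We next turn to the monic rank of Bik, Draisma, Oneto and Ventura \cite{BDOV}. Let $X$ be the cone of highest weight vectors and let $h\in V^*$ be a highest weight vector. The {\em monic rank} of a vector $v$ with $h(v)\neq0$ is the least $k\geq1$ such that $kv/h(v)$ is a sum of $k$ points of $X\cap h^{-1}(1)$. In \cite[Question 1.7]{BDOV} it is asked whether the maximal rank always equals the maximal monic rank, and this is confirmed for binary forms and in four further cases. The case of forms in more variables is singled out there for its consequences. The answer in that case is negative.

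\begin{theorem}\label{thm:Monic}
Fix $n\geq8$, let $V=\KK[x_1,\dots,x_n]_{(d)}$ and let $X$ be the cone of $d$-th powers of linear forms. Then
$$
\rmax(X)\leq(1+o(1))\frac{N}{n-1/2}\qquad\text{as }d\to\infty,
$$
whereas the maximal monic rank is at least $(N-1)/(n-1)$. So the two maximal ranks differ for all sufficiently large $d$.
\end{theorem}

Three ingredients of our proofs come from earlier work. The criterion by a vanishing sum is \cite[Lemma 2.1]{BM}. Its combination with the orbit of a finite diagonal group is used for sums of powers in \cite[Lemma 2]{BS}. The bound on the number of translates of a subspace needed to span $V$ is the stationarity argument of \cite{BC}, which goes back to {\AA}dlandsvik \cite{Ad} and Nenashev \cite{Ne}. That number is also studied, under the name additive diameter, by Jezernik and \v{S}penko \cite{JS1,JS2}. The new ingredient is Proposition~\ref{prop:Grading}. It provides a relation as in Example~\ref{ex:line}, valid on all of $V$, whose terms move a general translate of a given small subspace to almost independent positions.

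\subsection*{Structure of the paper}
Section~\ref{sec:Basics} reduces upper bounds on the maximal rank to the construction of certain gradings of $V$. Section~\ref{sec:Tools} collects facts on Borel-stable subspaces and on classical Lie algebras. The gradings are constructed in Section~\ref{sec:Gradings}, where Theorem~\ref{thm:Main} is proved. The remaining results are derived in Section~\ref{sec:Orbits}.

\section{The basics of vanishing sums}\label{sec:Basics}

We use the following notation:
\begin{itemize}
\item $\TT\subseteq B\subseteq G$ are a maximal torus and a Borel subgroup;
\item $\fg$ is the Lie algebra of $G$, $\fn$ is the sum of its positive root spaces and $Q$ is the root lattice;
\item $\lambda$ is the highest weight of $V$ and $V_\mu$ is the weight space of weight $\mu$; and
\item $X^\circ\subseteq X$ is a non-empty open subset stable under $G$ and $\KK^*$. After shrinking it, we assume that it is smooth.
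\end{itemize}
The next two lemmas are known, and we include their short proofs.

\begin{lemma}[{\cite[Lemma 2.1]{BM}}]\label{lm:Zero}
Suppose that $p_1,\dots,p_r\in X^\circ$ satisfy $\sum_ip_i=0$ and $\sum_iT_{p_i}X=V$. Then every vector of $V$ is a sum of $r$ points of $X^\circ$.
\end{lemma}
\begin{proof}
The addition map $(X^\circ)^r\to V$ is smooth at $(p_1,\dots,p_r)$. So its image contains an open neighbourhood of $0$. The image is also stable under $\KK^*$, and hence equals $V$.
\end{proof}

\begin{lemma}[{cf.\ \cite[Section 3]{BC}}]\label{lm:Fill}
Let $E\subseteq V$ be a subspace of dimension $e>0$. Then $V$ is the sum of at most $N/e+e$ translates $gE$ with $g\in G$.
\end{lemma}
\begin{proof}
For $g\in G^k$ put $W(g)=g_1E+\dots+g_kE$. Let $w_k$ be its dimension for general $g$, and put $e_k=w_{k+1}-w_k$ for $k\geq0$. For general $g\in G^k$ we have $\dim(E\cap W(g))=e-e_k$. So the sequence $(e_k)$ is weakly decreasing.

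Suppose that $e_k=e_{k+1}<e$. Then for general $g_1,\dots,g_{k+1}$ we have
$$
E\cap W(g_1,\dots,g_k)=E\cap W(g_1,\dots,g_{k+1})=E\cap W(g_2,\dots,g_{k+1}).
$$
Applying this $k$ times shows that the non-zero space $F=E\cap W(g)$ is the same for all general $g\in G^k$. Given $\gamma\in G$, we may replace each $g_i$ by $\gamma^{-1}g_i$, and find that $\gamma F\subseteq W(g)$ for general $g$. Since $V$ is irreducible, finitely many of the $\gamma F$ span $V$. Hence $w_k=N$ and $e_k=0$.

So before $w_k$ reaches $N$, the number $e_k$ equals $e$ at most $N/e$ times and takes each of the values $1,\dots,e-1$ at most once.
\end{proof}

\begin{definition}
A {\em grading} is a homomorphism $\varphi\colon Q\to\Psi$ to a finite abelian group. For $\psi\in\Psi$, let $V^\psi$ be the sum of the $V_\mu$ with $\varphi(\mu-\lambda)=\psi$ and let $\pi_\psi\colon V\to V^\psi$ be the projection. The grading {\em has a gap} if $V^\chi=0$ for some $\chi\in\Psi$. For a subspace $T\subseteq V$ we put
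$$
\rho_\psi(T):=\max_{g\in G}\dim\pi_\psi(gT),\qquad \rho(T):=\frac1{|\Psi|}\sum_{\psi\in\Psi}\rho_\psi(T).
$$
\end{definition}

Each of these maxima is attained on a dense open subset of $G$. So one element $g$ attains all of them, while in proving lower bounds we are free to use a different $g$ for each $\psi$.

\begin{proposition}\label{prop:Criterion}
Fix a grading with a gap, let $p\in X^\circ$ and put $T=T_pX$. Then every vector of $V$ is a sum of at most
$$
\frac{N}{\rho(T)}+|\Psi|^2m
$$
points of $X^\circ$.
\end{proposition}
\begin{proof}
After replacing $p$ by a general translate, we have $\dim\pi_\psi(T)=\rho_\psi(T)$ for all $\psi$. Let a character $\gamma\colon\Psi\to\KK^*$ act on $V^\psi$ by the scalar $\gamma(\psi)$. Since $\KK^*$ is divisible, the homomorphism $\gamma\circ\varphi$ extends from $Q$ to the character lattice of $\TT$. So it is evaluation at some $t\in\TT$, and $\gamma$ acts on $V$ as $\lambda(t)^{-1}t$. In particular $\gamma$ preserves $X^\circ$.

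Choose $\chi$ with $V^\chi=0$. The $|\Psi|$ points $\gamma(\chi)^{-1}\gamma p\in X^\circ$ have sum $|\Psi|\cdot\pi_\chi(p)=0$. Their tangent spaces span
$$
E:=\sum_\gamma\gamma T=\bigoplus_\psi\pi_\psi(T),
$$
which has dimension $e=|\Psi|\rho(T)\leq|\Psi|m$. Translate these points by the group elements given by Lemma~\ref{lm:Fill}. This gives at most $|\Psi|(N/e+e)$ points to which Lemma~\ref{lm:Zero} applies.
\end{proof}

\section{Representation theory tools}\label{sec:Tools}

\subsection{Borel-stable subspaces}
We know nothing about the tangent spaces of $X$, so we degenerate them.

\begin{lemma}\label{lm:Borel}
For every subspace $T\subseteq V$ there is a $B$-stable subspace $T_0\subseteq V$ of the same dimension such that $\rho(T)\geq\rho(T_0)$ for every grading.
\end{lemma}
\begin{proof}
By Borel's fixed point theorem, the closure of the $G$-orbit of $T$ in the Grassmannian contains a $B$-stable subspace $T_0$. The closed condition $\dim\pi_\psi(\,\cdot\,)\leq\rho_\psi(T)$ holds on the orbit, and hence on all translates of $T_0$.
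\end{proof}

Choose a root vector $y_\beta$ for each positive root $\beta$. The {\em weight} $\wt(M)$ of a monomial $M$ in the $y_\beta$ is the sum of the corresponding roots. The next lemma is the usual degeneration along the Poincar\'e--Birkhoff--Witt filtration; compare \cite{FFL}.

\begin{lemma}\label{lm:Monomials}
Let $T\subseteq V$ be $B$-stable of dimension $m>0$. There is a set $\cM$ of $m$ monomials in $\Sym(\fn)$, closed under taking divisors, such that:
\begin{enumerate}
\item the weights of $T$, with multiplicities, are the $\lambda-\wt(M)$ with $M\in\cM$;
\item each $M\in\cM$, with its factors multiplied in $U(\fn)$ in any order, acts on $T$ as a non-zero operator; and
\item each $M\in\cM$ contains at most $\log_2m$ distinct variables.
\end{enumerate}
\end{lemma}
\begin{proof}
The $U(\fn)$-module $V^*$ is generated by a vector of weight $-\lambda$. So the same holds for its quotient $T^*$. Filter $T^*$ by applying the degree filtration of $U(\fn)$ to this generator. The associated graded module is the quotient of $\Sym(\fn)$ by a homogeneous $\TT$-stable ideal. Let $\cM$ be its set of standard monomials for some monomial order. This set is closed under divisors and is a basis of the quotient, which gives (1). Each of its elements, in any order, acts non-trivially on the generator of $T^*$. Transposing gives (2). Finally, a monomial with $k$ distinct variables has at least $2^k$ divisors.
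\end{proof}

To bound the degrees of these monomials we will use the following identity.

\begin{lemma}\label{lm:Commutator}
Suppose that $y_r,u_r,z_r\in\fg$, for $1\leq r\leq k$, satisfy
\begin{equation}\label{eq:comm}
[u_r,z_r]=y_r,\qquad [u_r,z_{r'}]=0\ \text{ for }r\neq r',\qquad [u_r,y_{r'}]=0\ \text{ for all }r,r'.
\end{equation}
Then $\ad(u_1)\cdots\ad(u_k)(z_1\cdots z_k)=y_1\cdots y_k$ in $U(\fg)$. In particular, if $x\in V$ is killed by all $u_r$, then $u_1\cdots u_kz_1\cdots z_kx=y_1\cdots y_kx$.
\end{lemma}
\begin{proof}
The derivation $\ad(u_r)$ replaces $z_r$ by $y_r$ and kills all other factors.
\end{proof}

We also recall a standard fact about an $\fsl_2$-triple in $\fg$ with semisimple element $H$ and lowering operator $f$:
\begin{equation}\label{eq:sl2}
\text{$f^j$ is injective on the sum of the eigenspaces of $H$ in $V$ with eigenvalue $\geq j$.}
\end{equation}

\subsection{Classical Lie algebras}\label{ssec:classical}
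Fix a simple factor of $\fg$ of classical type whose natural representation has dimension $n\geq100$. In this subsection, weights are restricted to this factor. Number the weights $L_1,\dots,L_n$ of the natural representation in the usual way, so that every positive root has the form $L_i-L_j$ with $i<j$. Put $\ol{i}=n+1-i$. In types B, C and D we have $L_{\ol i}=-L_i$. In all types, $L_i-L_j$ is a root whenever $j\notin\{i,\ol i\}$.

We introduce coordinates as follows.
\begin{itemize}
\item In type A, we write $\lambda=\sum_{i\leq n}\lambda_iL_i$ with $\lambda_{\lceil n/2\rceil}=0$, and we write elements of $Q$ with coordinate sum zero. This gives integer coordinates $\mu_i$ to every weight $\mu$ of $V$.
\item In the other types, we write $\mu=\sum_{i\leq n/2}\mu_iL_i$, and we put $\mu_{\ol i}:=-\mu_i$.
\end{itemize}
Let $|\mu|$ be the sum of the $|\mu_i|$, taken over $i\leq n$ in type A and over $i\leq n/2$ otherwise. Every root $\beta$ has $|\beta|\leq2$. Every weight $\mu$ of $V$ lies in the convex hull of the Weyl group orbit of $\lambda$, so that $|\mu|\leq|\lambda|$.

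Now fix an integer $1\leq K\leq n/20$. A {\em block} is a set $J=\{j_1,\dots,j_K\}$ of $K$ integers in the interval $(K,n/3]$. We put
$$
a(\mu):=\sum_{i\leq K}\mu_i,\qquad b(\mu):=-\sum_{i\leq K}\mu_{\ol i},\qquad S_J(\mu):=\sum_{j\in J}\mu_j.
$$
Note that $a=b$ outside type A. Let $f_J^+$ be a sum of root vectors for the $K$ roots $L_{j_i}-L_i$, and let $f_J^-$ be a sum of root vectors for the $K$ roots $L_{\ol i}-L_{j_i}$. So $f_J^+$ raises $S_J$ by one and lowers $a$ by one, while $f_J^-$ lowers both $S_J$ and $b$ by one. Neither changes $S_{J'}$ for a block $J'$ disjoint from $J$.

\begin{lemma}\label{lm:Blocks}
The following statements hold.
\begin{enumerate}
\item The elements $f_J^+$ and $f_J^-$ are the lowering operators of $\fsl_2$-triples whose semisimple elements act on $V_\mu$ by $a(\mu)-S_J(\mu)$ and $b(\mu)+S_J(\mu)$, respectively.
\item Every weight $\mu$ of $V$ satisfies $-b(\lambda)\leq S_J(\mu)\leq a(\lambda)$.
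\item The number $D:=a(\lambda)+b(\lambda)$ satisfies $D\geq\min(|\lambda|,K/2)$ and
$$
N\geq(1+D/n)^{n/4}\geq2^{\min(D,n)/4}.
$$
\end{enumerate}
\end{lemma}
\begin{proof}
The $K$ roots in each sum have disjoint supports, so their $\fsl_2$-triples commute. Adding the triples gives (1). The functions $S_J$ and $-S_J$ are conjugate under the Weyl group to $a$ and $b$, which are non-negative on positive roots. This gives (2).

Both $a(\lambda)$ and $b(\lambda)$ are non-negative. If $\lambda_K$ or $\lambda_{\ol K}$ is non-zero, then one of them is at least $K/2$. Otherwise all non-zero coordinates of $\lambda$ are among the first $K$ and the last $K$, and $D\geq|\lambda|$.

In Weyl's dimension formula, a positive root $\beta$ contributes a factor of at least $1+\langle\lambda,\beta^\vee\rangle/n$, because coroots have height at most $n$. For fixed $j\in(K,n/3]$, the numbers $\langle\lambda,\beta^\vee\rangle$ for the roots $L_i-L_j$ and $L_j-L_{\ol i}$ with $i\leq K$ add up to $D$. So these roots together contribute at least $1+D/n$. There are at least $n/4$ values of $j$. The last inequality follows from $1+x\geq2^x$ for $0\leq x\leq1$.
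\end{proof}

\section{Gradings with a gap}\label{sec:Gradings}

In this section we assume the hypotheses of Theorem~\ref{thm:Main} and put
$$
\eta:=\ell^{-2\delta}.
$$
We take $\ell$ large in terms of $\eps$, and the constants in $O(\cdot)$ are absolute. Note that $\delta<1/200$ and $N>\ell$.

\begin{proposition}\label{prop:Grading}
Let $T\subseteq V$ be a $B$-stable subspace of dimension $m$. Then there is a grading with a gap such that
$$
\rho(T)\geq(1-O(\eta))\,m\qquad\text{and}\qquad|\Psi|\leq N^{\eps/2}.
$$
\end{proposition}

Let $\cM$ be as in Lemma~\ref{lm:Monomials}. Each of its monomials contains at most $\ell^\delta$ distinct variables. The idea is to base the grading on a part of $G$ that most of these monomials do not see. Most of $T$ then lies in $V^0$, and lowering operators carry it injectively into almost every $V^\psi$. Let $s$ be the number of simple factors of $\fg$ and write $V=V_1\otimes\dots\otimes V_s$ accordingly. We distinguish three cases.

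\subsection{Many simple factors}
Suppose that $s\geq\ell^{5\delta}$ and put $k=\lceil\ell^{2\delta}\rceil$. The $\lfloor s/2\rfloor$ smallest of the $V_i$ have dimension at most $N^{2/s}$. From the corresponding factors we form at least $\ell^{3\delta}/3$ disjoint sets of $k$ factors each. For one of these sets, say $I$, only $O(\eta m)$ monomials of $\cM$ contain a root vector from a factor in $I$.

Take a principal $\fsl_2$-triple in the sum of the factors in $I$. Its semisimple element $H$ is the sum of their positive coroots. Let $f$ be its lowering operator and put $D=\lambda(H)$. Since each factor acts non-trivially, we have
$$
k\leq D\leq\sum_{i\in I}(\dim V_i-1).
$$
Define $\varphi\colon Q\to\Psi:=\ZZ/(D+2)$ by $\varphi(\beta)=-\beta(H)/2$. Only the classes $0,\dots,D$ occur in $V$, so there is a gap.

The eigenspace $T'$ of $H$ in $T$ with eigenvalue $D$ has codimension $O(\eta m)$ in $T$. For $x\in T'$ and $0\leq j\leq D$ we have $\pi_j(\exp(f)x)=f^jx/j!$. So \eqref{eq:sl2} gives $\rho_j(T)\geq\dim T'$, and
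$$
\rho(T)\geq\left(1-\frac1{D+2}\right)\dim T'\geq(1-O(\eta))\,m.
$$
Finally $k\leq s\leq\log_2N$, and hence $|\Psi|\leq kN^{2/s}\leq N^{\eps/2}$. This settles the first case.\bigskip

From now on we assume that $s<\ell^{5\delta}$. Then every simple factor has rank at least $\ell^{1-6\delta}$. So it is classical, and the notation of Subsection~\ref{ssec:classical} applies to it. Let $d_i\geq1$ be the value of $|\lambda|$ in the $i$-th factor.

By an {\em index} we mean an integer $1\leq j\leq n/3$ attached to one of the factors. A monomial {\em meets} the index $j$ if it contains some $y_\beta$ from that factor with $\beta_j\neq0$ or $\beta_{\ol j}\neq0$. Each monomial of $\cM$ meets at most $2\ell^\delta$ indices. Therefore:
\begin{equation}\label{eq:average}
\text{among $P$ disjoint sets of indices, one is met by at most $2\ell^\delta m/P$ elements of $\cM$.}
\end{equation}

\subsection{Large highest weights}
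Suppose that $d_i\geq\ell^{3\delta}$ for some $i$. We work in that factor. Put $k=\lfloor2\ell^\delta\rfloor+1$, so that $m^2<2^k$.

Apply \eqref{eq:average} to $\lceil\ell^{3\delta}\rceil$ consecutive intervals of $2k$ indices each, the first starting at $\lceil2\ell^{3\delta}\rceil$. We obtain an interval $C$ that is met by $O(\eta m)$ monomials. Put $K=\max C$, so that $2\ell^{3\delta}\leq K=O(\ell^{4\delta})$. There is room for $\lceil\ell^{3\delta}\rceil$ disjoint blocks of size $K$. By \eqref{eq:average} again, some block $J$ is met by $O(\eta m)$ monomials.

\begin{lemma}\label{lm:Depth}
If $M\in\cM$ does not meet $C$, then $a(\wt M)<2k$ and $b(\wt M)<2k$.
\end{lemma}
\begin{proof}
It suffices to treat $a$, since in type A the argument for $b$ is obtained by reversing the order of the coordinates. A root $\beta$ with $a(\beta)>0$ can be written as $L_i-L_j$ with $i\leq K<j$, and it has $a(\beta)\leq2$. So if $a(\wt M)\geq2k$, then $M$ has a divisor $y_1\cdots y_k$ in which $y_r$ has root $L_{i_r}-L_{j_r}$ with $i_r\leq K<j_r$. As $M$ does not meet $C$, we have $i_r<\min C$ and $\ol{j_r}\notin C$. By Lemma~\ref{lm:Monomials}, the operator $y_1\cdots y_k$ is non-zero on $T$.

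Choose any $c_1<\dots<c_k$ in $C$. Let $u_r$ and $z_r$ be root vectors for the positive roots $L_{i_r}-L_{c_r}$ and $L_{c_r}-L_{j_r}$, scaled so that $[u_r,z_r]=y_r$. The other brackets in \eqref{eq:comm} have weights $\beta$ with $|\beta|\geq3$, so they vanish. All these elements preserve $T$. Hence Lemma~\ref{lm:Commutator} shows that $z_1\cdots z_k$ is non-zero on $T$. Different sets $\{c_1,\dots,c_k\}$ give elements of $\End(T)$ of different weights. Thus $m^2\geq\binom{2k}{k}\geq2^k$, a contradiction.
\end{proof}

Let $T'$ be the sum of the weight spaces of $T$ whose weights $\mu$ satisfy
$$
S_J(\mu)=S_J(\lambda),\qquad a(\mu)\geq a(\lambda)-2k,\qquad b(\mu)\geq b(\lambda)-2k.
$$
By the lemma, each monomial that meets neither $C$ nor $J$ gives such a weight. So $T'$ has codimension $O(\eta m)$ in $T$.

Consider the non-negative integers
$$
D^+:=a(\lambda)-S_J(\lambda),\qquad D^-:=b(\lambda)+S_J(\lambda),\qquad D:=D^++D^-.
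$$
By Lemma~\ref{lm:Blocks}(3) we have $D\geq\ell^{3\delta}$. Let $\varphi\colon Q\to\Psi:=\ZZ/(D+2)$ be the reduction of $S_J$. By Lemma~\ref{lm:Blocks}(2), the integer $S_J(\mu-\lambda)$ lies in $[-D^-,D^+]$ for every weight $\mu$ of $V$. So there is a gap.

For $x\in T'$ and $0\leq j\leq D^\pm-2k$ we have
$$
\pi_{\pm j}\left(\exp(f_J^\pm)x\right)=(f_J^\pm)^jx/j!.
$$
This map is injective on $T'$ by Lemma~\ref{lm:Blocks}(1) and \eqref{eq:sl2}. So $\rho_\psi(T)\geq\dim T'$ for at least $D-4k$ classes $\psi$. As $k/D=O(\eta)$, we get $\rho(T)\geq(1-O(\eta))m$.

It remains to bound $|\Psi|=D+2$, for which we use Lemma~\ref{lm:Blocks}(3). If $D\leq n$, then $D\leq4\log_2N$. If $D>n$, then $n\leq4\log_2N$ and $D+2\leq n(1+D/n)\leq nN^{4/n}$. In both cases $|\Psi|\leq N^{\eps/2}$. This settles the second case.

\subsection{Small highest weights}
Suppose that $d_i<\ell^{3\delta}$ for all $i$, and put $d=d_1+\dots+d_s<\ell^{8\delta}$. A cyclic grading as above would now lose too many classes. We use a product of $t$ cyclic groups instead, where
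$$
t:=\lfloor d/2\rfloor+1.
$$

The coordinates of $\lambda$ are integers, since otherwise some $d_i$ would be at least half the rank of its factor. So $V_i$ is a constituent of a tensor product of $d_i$ natural representations and their duals. Moreover, by repeatedly moving one unit along a root string from a coordinate of absolute value $\geq2$ to a zero coordinate, we find a weight of $V_i$ with exactly $d_i$ non-zero coordinates. If the factor has rank $\ell_i$, then the Weyl group orbit of this weight has at least $\binom{\ell_i}{d_i}\geq(\ell_i/d_i)^{d_i}\geq\ell^{d_i/2}$ elements. Thus
\begin{equation}\label{eq:size}
\ell^{d/2}\leq N\leq(2\ell+1)^d.
\end{equation}

In every factor we take $K=\lceil\ell^{1-30\delta}\rceil$. Since $K>d$, the weight $\lambda$ vanishes on all blocks. Each factor has an {\em upper reservoir}, consisting of the coordinates $1,\dots,K$. A factor of type A also has a {\em lower reservoir}, consisting of $\ol1,\dots,\ol K$. For a reservoir $R$ and $i\leq K$ we put
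$$
(\sigma_R,\ L_{R,i},\ \kappa_R):=\begin{cases}(+,\ L_i,\ a)&\text{if $R$ is upper,}\\(-,\ -L_{\ol i},\ b)&\text{if $R$ is lower.}\end{cases}
$$
We call $\kappa_R(\mu)$ the {\em content} of $R$, and $\kappa:=\sum_R\kappa_R$ the {\em total content}. Note that $\kappa(\lambda)=d$.

The function $\kappa$ takes the values $0,1,2$ on positive roots. So it defines a parabolic subalgebra $\fl\oplus\fu_1\oplus\fu_2$ containing $\fn$. Here $\fu_2$ is an ideal, whose roots are those of the form $L_i-L_{\ol j}$ with $i,j\leq K$. Let $V'\subseteq V$ be the subspace of vectors killed by $\fu_2$. It is stable under the parabolic subalgebra.

Every weight $\mu$ of $V'$ satisfies $\mu_i\geq\mu_{\ol j}$ for distinct $i,j\leq K$, in each factor. Since $|\mu|\leq d<K-1$, for a given $i$ we can choose $j$ with $\mu_{\ol j}=0$, and for a given $j$ we can choose $i$ with $\mu_i=0$. Hence
\begin{equation}\label{eq:signs}
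\mu_i\geq0\geq\mu_{\ol i}\qquad\text{for all weights $\mu$ of $V'$ and all $i\leq K$.}
\end{equation}
In particular, all contents are non-negative on $V'$.

\begin{lemma}\label{lm:Killed}
The subspace $T\cap V'$ has codimension $O(\eta m)$ in $T$.
\end{lemma}
\begin{proof}
Fix a factor. By \eqref{eq:average}, some index $c\in(K,n/3]$ is met by at most $8\ell^\delta m/n$ monomials. So the weight spaces of $T$ with $\mu_c\neq0$ have total dimension at most $8\ell^\delta m/n$. The root vectors for $L_i-L_c$ and $L_c-L_{\ol i}$, with $i\leq K$, preserve $T$ and change $\mu_c$. Hence each has rank at most $16\ell^\delta m/n$ on $T$. Their brackets span the part of $\fu_2$ in this factor. Summing over these $2K$ operators and over all factors, we find that the codimension is $O(sK\ell^{\delta}m/\ell^{1-6\delta})=O(\eta m)$.
\end{proof}

The next lemma uses the exponent $1/2$ in an essential way.

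\begin{lemma}\label{lm:Content}
Every weight $\mu$ of $T\cap V'$ has $\kappa(\mu)\geq t$.
\end{lemma}
\begin{proof}
Let $x\in T\cap V'$ be non-zero of weight $\mu$, and put $k=d-\kappa(\mu)$. Then $0\leq k\leq d$, and we must show that $k<d/2$.

The vectors of $V$ killed by $\fu_1\oplus\fu_2$ form the irreducible $\fl$-module of highest weight $\lambda$, so their weights have total content $d$. Apply root vectors from $\fu_1$ to $x$ for as long as the result can be kept non-zero. We stay inside $V'$ and raise $\kappa$ by one at each step. So there are root vectors $y_1,\dots,y_k\in\fu_1$ with $y_1\cdots y_kx\neq0$. The root of $y_r$ has the form $L_{R_r,i_r}-\nu_r$, where $R_r$ is a reservoir and $\nu_r=\sigma_{R_r}L_j$ for some $K<j<\ol K$.

Choose $c_1<\dots<c_k$ in $\{1,\dots,K\}$, avoiding all $i_r$ and all $c$ for which $\mu_c\neq0$ or $\mu_{\ol c}\neq0$ in some factor. At least $K-2d$ numbers are available. Let $u_r\in\fl$ and $z_r\in\fu_1$ be root vectors for
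$$
L_{R_r,i_r}-L_{R_r,c_r}\qquad\text{and}\qquad L_{R_r,c_r}-\nu_r,
$$
scaled so that $[u_r,z_r]=y_r$. Each other bracket in \eqref{eq:comm} either involves two different factors or has a weight $\beta$ with $|\beta|\geq3$. So it vanishes. The vector $u_rx$ lies in $V'$, and its weight violates \eqref{eq:signs} at $c_r$ or $\ol{c_r}$. So $u_rx=0$.

By Lemma~\ref{lm:Commutator}, the vector $z_1\cdots z_kx\in T$ is non-zero. Its weight determines the set $\{c_1,\dots,c_k\}$. Together with \eqref{eq:size}, this gives
$$
\ell^{(1-39\delta)k}\leq\left(\frac{K-2d}{d}\right)^k\leq\binom{K-2d}{k}\leq m\leq N^{1/2-\eps}\leq\ell^{(1+\delta)(1/2-\eps)d}.
$$
As $\eps=100\delta$, we have $(1+\delta)(1/2-\eps)<(1-39\delta)/2$. Hence $k<d/2$.
\end{proof}

We now define the grading. Put
$$
q:=\lceil t\ell^{2\delta}\rceil=O(\ell^{10\delta}),\qquad\Psi:=(\ZZ/q)^t,\qquad\Sigma:=(\ZZ/q)\setminus\{1,-1\}.
$$
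A {\em system} is a family of pairwise disjoint blocks $J(R,r,w)$, one for each reservoir $R$, each $r\in\{1,\dots,t\}$ and each $w\in\Sigma$, where $J(R,r,w)$ lies in the factor of $R$. A system takes up at most $2tqK=O(\ell^{1-12\delta})$ indices in each factor. So there is room for $\lceil\ell^{3\delta}\rceil$ disjoint systems. By \eqref{eq:average} we can fix one that is met by $O(\eta m)$ monomials.

Let $T'$ be the sum of the weight spaces of $T\cap V'$ on which $S_J$ vanishes for all blocks $J$ of this system. By Lemma~\ref{lm:Killed}, it has codimension $O(\eta m)$ in $T$. Define $\varphi=(\varphi_1,\dots,\varphi_t)\colon Q\to\Psi$ by
$$
\varphi_r(\beta):=\sum_R\sum_{w\in\Sigma}\sigma_R\,w\,S_{J(R,r,w)}(\beta).
$$

This grading has a gap at $(1,\dots,1)$. Indeed, suppose that $\varphi_r(\mu-\lambda)=1$ for a weight $\mu$ of $V$. Since $1\neq0$ and $1\notin\pm\Sigma$, the absolute values of the coordinates of $\mu$ in the blocks $J(R,r,w)$, for this $r$ and all $R$ and $w$, add up to at least $2$. This cannot happen for every $r$, because $2t>d$.

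\begin{lemma}\label{lm:Injective}
We have $\rho_\psi(T)\geq\dim T'$ for all $\psi\in\Sigma^t$.
\end{lemma}
\begin{proof}
Write $f_{R,r}:=f^{\sigma_R}_{J}$ with $J=J(R,r,\psi_r)$. This operator raises $\sigma_RS_J$ by one and lowers $\kappa_R$ by one. It changes no other block sum of the system and no other content. Put
$$
g:=g_t\cdots g_1,\qquad g_r:=\prod_R\exp(f_{R,r}),
$$
with the reservoirs in any order. Suppose that $x\in T'$ is non-zero and that $\pi_\psi(gx)=0$.

Let $R_1,\dots,R_t$ be any sequence of reservoirs. Decompose $gx$ according to the block sums of the system. The component in which the sum over $J(R_r,r,\psi_r)$ equals $\sigma_{R_r}1$ for each $r$, and all other block sums are zero, is
$$
f_{R_t,t}\cdots f_{R_1,1}\,x.
$$
It is one of the components of $\pi_\psi(gx)$, so it is zero. Next decompose $x$ according to the tuple of contents $(\kappa_R)_R$, and let $x'$ be a non-zero component. The operator above shifts this tuple by a fixed amount. So it kills $x'$ as well, for every sequence $R_1,\dots,R_t$.

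The contents of $x'$ are non-negative, and by Lemma~\ref{lm:Content} they add up to at least $t$. So we can choose the sequence such that each reservoir occurs at most as often as its content. Consider the moment at which $f_{R_r,r}$ is applied. The sum over its own block is still zero, and the content of $R_r$ is still at least one. By Lemma~\ref{lm:Blocks}(1) and \eqref{eq:sl2}, the result is again non-zero. Hence $f_{R_t,t}\cdots f_{R_1,1}x'\neq0$, a contradiction.
\end{proof}

It follows that $\rho(T)\geq(1-2/q)^t\dim T'\geq(1-O(\eta))m$. Since $t\leq d$, the lower bound in \eqref{eq:size} gives
$$
|\Psi|=q^t\leq\ell^{11\delta d}\leq N^{22\delta}\leq N^{\eps/2}.
$$
This settles the third case and completes the proof of Proposition~\ref{prop:Grading}.

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
The lower bound is a dimension count. For the upper bound, let $T$ be the tangent space at a point of $X^\circ$. By Lemma~\ref{lm:Borel} and Proposition~\ref{prop:Grading}, there is a grading with a gap such that $\rho(T)\geq(1-O(\eta))m$ and $|\Psi|^2\leq N^\eps$. By Proposition~\ref{prop:Criterion}, every vector is a sum of at most
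$$
\left(1+O(\eta)+\frac{N^\eps m^2}{N}\right)\frac Nm
$$
points of $X^\circ$. Here $N^{\eps-1}m^2\leq N^{-\eps}\leq\ell^{-\eps}\leq\eta$. As $\eta=\ell^{-2\delta}$, the first factor is at most $1+\ell^{-\delta}$ for large $\ell$.
\end{proof}

\section{Orbits and minimal orbits}\label{sec:Orbits}

\subsection{Groups of large rank}

\begin{proof}[Proof of Theorem~\ref{thm:Orbits}]
In both parts, $X$ is the closure of a set $X^\circ=\KK^*Gv$, which is open in $X$. So $m\leq\dim G+1\leq3\ell^2$, and the condition on $\log_2m$ in Theorem~\ref{thm:Main} holds for large $\ell$. It remains to check that $m\leq N^{1/2-\eps'}$ for some $\eps'>0$ depending only on $\eps$. This is clear in (ii). It is also clear in (i) when $N\geq\ell^5$.

So let $X$ be the cone of highest weight vectors and assume that $N<\ell^5$. Lemma~\ref{lm:Blocks}(3), with $K=\lfloor n/20\rfloor$, shows that $|\lambda|=O(\log\ell)$. Hence only $O(\ell\log\ell)$ positive roots are not orthogonal to $\lambda$. The number of these roots is $m-1$. As $N\geq\ell^{2+\eps}$, the required inequality follows.
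\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Instances}]
All lower bounds are dimension counts. Parts (i) and (ii) follow from Theorem~\ref{thm:Orbits}(i), since $N\geq\binom n3$. Part (iii) follows from Theorem~\ref{thm:Orbits}(ii), since $N\geq\binom n5$ and $\KK^*\SL_n\cdot p=\GL_n\cdot p$. For (iv) and (v) we apply Theorem~\ref{thm:Main} to $\SL_n$ and to $(\SL_n)^d$. In both cases $m=d(n-1)+1$, which is at most $N^{2/5}$ for large $\ell$.
\end{proof}

\subsection{Forms of large degree and the monic rank}

Theorem~\ref{thm:Main} is not precise enough to distinguish $N/m$ from $(N-1)/(m-1)$. For forms, an explicit grading is.

\begin{proof}[Proof of Theorem~\ref{thm:Monic}]
The sums of $k$ points of $X\cap h^{-1}(1)$ form a set of dimension at most $k(n-1)$, and $h^{-1}(1)$ has dimension $N-1$. This gives the lower bound on the maximal monic rank, as observed in \cite{BDOV}.

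Put $q=\lfloor d/3\rfloor+2$ and $\Psi=(\ZZ/q)^3$. Grade each monomial by its exponents of $x_2,x_3,x_4$ modulo $q$. Since $3(q-1)>d$, there is a gap at $(-1,-1,-1)$. Take $p=(x_1+\dots+x_n)^d$. The tangent space $T=T_pX$ consists of the forms
$$
\sum_ic_ix_i\frac{\partial p}{\partial x_i}=\sum_\alpha(c\cdot\alpha)\binom d\alpha x^\alpha,\qquad c\in\KK^n.
$$
So $\dim\pi_\psi(T)$ is the dimension of the span of the exponent vectors $\alpha$ of class $\psi$. These vectors have coordinate sum $d$, so they are linearly independent as soon as they are affinely independent.

Represent $\psi$ by a monomial $M$ in $x_2,x_3,x_4$ with exponents below $q$, and let $e$ be its degree. If $e<d$, then the monomials $Mx_j^{d-e}$ with $j\notin\{2,3,4\}$ show that $\dim\pi_\psi(T)\geq n-3$. If $e\leq d-q$, then we can add the three monomials $Mx_i^qx_1^{d-e-q}$ with $i\in\{2,3,4\}$, and $\dim\pi_\psi(T)=n$.

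As $d\to\infty$, the proportion of classes with $e\geq d$ tends to $0$. The proportion with $e>d-q$ tends to the volume of the part of the unit cube with coordinate sum above $2$, which is $1/6$. Thus $\rho(T)\geq n-1/2-o(1)$. Finally $|\Psi|^2m=O_n(d^6)=o(N)$, because $N$ has order $d^{n-1}$ and $n\geq8$. Now apply Proposition~\ref{prop:Criterion}.
\end{proof}

\subsection{The hypotheses of the main theorem}

\begin{remark}\label{rmk:half}
The exponent $1/2$ in Theorem~\ref{thm:Main} cannot be increased. Let $X$ be the cone of squares of quadrics in $\KK[x_1,\dots,x_n]_{(4)}$. Then $m=\binom{n+1}2$ and $N\sim m^2/6$. The sum of the squares of $r\leq m$ quadrics is invariant under the orthogonal group $\mathrm{O}_r$, which acts freely on linearly independent tuples. So these sums form a set of dimension at most $rm-\binom r2$. It follows that
$$
\rmax(X)\geq\left(1-\sqrt{2/3}-o(1)\right)m>1.1\cdot N/m
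$$
for large $n$. As $X$ is an orbit closure, this also shows that the exponent $4$ in Theorem~\ref{thm:Orbits}(ii) and the degree $5$ in Corollary~\ref{cor:Instances}(iii) cannot be lowered.
\end{remark}

\begin{remark}\label{rmk:rank}
It is the rank of $G$ that has to be large, and not just the dimension of $X$. Let $X\subseteq\KK[x,y]_{(d)}$ be the cone of binary forms killed by some non-zero form of degree $k$ in $\partial_x,\partial_y$, with $d$ large compared to $k$. This is the cone over the $k$-th secant variety of the rational normal curve, and $m=2k$. Suppose that $x^{d-k}y^k$ is a sum of $r$ points of $X$. Then it is killed by the least common multiple of $r$ forms of degree $k$, which is not divisible by $\partial_y^{k+1}$. Since the annihilator of $x^{d-k}y^k$ is $(\partial_y^{k+1},\partial_x^{d-k+1})$, we get $rk\geq d-k+1$. So $\rmax(X)\geq(2-o(1))N/m$ as $d\to\infty$, for every $k$.
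\end{remark}

\end{document}
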